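```latex
\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Plurisubharmonic functions and removable singularities of
hyperholomorphic connections.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\PP{\mathbb{P}}
\def\6{\partial}
\def\eps{\varepsilon}
\def\co{{\cal O}}
\def\cf{{\cal F}}
\def\ch{{\cal H}}
\def\cs{{\cal S}}
\def\tr{\operatorname{tr}}
\def\sing{\operatorname{Sing}}
\def\qed{ Q.E.D. }

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
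\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
A unitary connection on a hypercomplex manifold is called
hyperholomorphic if its curvature is $SU(2)$-invariant. Verbitsky
conjectured that on a hyperk\"ahler manifold such a connection, given
on the locally free part of a reflexive sheaf, has square-integrable
curvature. We prove this on every hypercomplex manifold, by means of an
extension theorem for quaternionic plurisubharmonic functions. More
generally, a hyperholomorphic connection defined outside of a closed
set of zero Hausdorff measure in codimension 4 has locally finite
energy, and is smooth outside of a trianalytic subvariety of real
codimension at least 8. Both codimensions are sharp.
\end{abstract}

\tableofcontents

\section{Introduction.}
In this article we prove that a hyperholomorphic connection has finite
energy near any singular set of real codimension greater than four.
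Nothing is assumed about the behaviour of the connection near this set.
This settles a conjecture made by Verbitsky in 2001. We also show that
the non-removable singularities form a trianalytic subvariety.

Our tool is the class of quaternionic plurisubharmonic functions on
hypercomplex manifolds, due to Alesker and Verbitsky \cite{AV}. The
square of the norm of a holomorphic section of a hyperholomorphic bundle
belongs to this class. Such functions, unlike subharmonic ones, cannot
tend to $+\infty$ along a small set.

We now give the precise statements. Throughout, $(X,I,J,K)$ is a
connected hypercomplex manifold of real dimension $4n$, $n\geq 2$. As in
\cite{AV}, quaternions act on $TX$ on the right. The unit quaternions
form the group $SU(2)$, which thus acts on differential forms. The
complex structures $aI+bJ+cK$ with $a^2+b^2+c^2=1$ are called {\itshape
induced}. A closed subset of $X$ is {\itshape trianalytic} if it is
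complex analytic for every induced complex structure.

\begin{definition}
A unitary connection $\nabla$ on a Hermitian vector bundle $(E,h)$ is
{\itshape hyperholomorphic} if its curvature $\Theta$ is
$SU(2)$-invariant. We then call $(E,h,\nabla)$ a hyperholomorphic
bundle.
\end{definition}

\begin{remark}
(1) An invariant 2-form has type $(1,1)$ for every induced complex
structure $L$. So $\nabla$ makes $E$ a holomorphic bundle on each
$(X,L)$.

(2) For any hyperhermitian metric on $X$ one has $\Lambda\Theta=0$,
where $\Lambda$ is the trace of a $(1,1)$-form. Thus $h$ is a Yang-Mills
metric.

(3) The {\itshape energy} of $\nabla$ is $\int|\Theta|^2$. Its local
finiteness does not depend on the metric on $X$.
\end{remark}

For a coherent sheaf $F$ let $\sing F$ be the set where $F$ is not
locally free. If $F$ is reflexive then $\sing F$ has complex codimension
at least 3 (\cite{OSS}, Ch.~II, \S1.1). The Yang-Mills theory of
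reflexive sheaves, due to Bando and Siu \cite{BS}, applies to
connections of finite energy. Verbitsky's theory of hyperholomorphic
sheaves \cite{V2} therefore includes this condition in the definition.
It is hard to verify for connections which arise in examples, such as
those on direct images. This led to the following conjecture.

\begin{conjecture}[\cite{V1}, Conjecture 4.18]\label{conj}
Let $X$ be hyperk\"ahler and let $F$ be a reflexive sheaf on $(X,I)$.
Then any hyperholomorphic connection on $F|_{X\setminus\sing F}$ has
locally square-integrable curvature on $X$.
\end{conjecture}

Verbitsky proved it when $\sing F$ is discrete. For compact $X$ he also
proved that $F$ is polystable, without deciding whether the given
connection has finite energy \cite{V1}. We know of no other cases in the
literature.

\begin{definition}\label{thin}
A closed set $Z\subset X$ is {\itshape thin} if locally it has a
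filtration by closed sets $Z=Z_0\supset Z_1\supset\dots\supset
Z_k=\emptyset$ such that each $Z_j\setminus Z_{j+1}$ is a smooth
submanifold of real codimension at least 3, none of whose tangent spaces
contains a quaternionic hyperplane.
\end{definition}

\begin{example}\label{thinex}
A quaternionic hyperplane has real codimension 4. Hence every real
analytic set of codimension at least 5 is thin, since it can be
stratified \cite{Lo}. In particular $\sing F$ is thin for any reflexive
$F$.
\end{example}

Our first main result contains Conjecture \ref{conj} as the case when
$X$ is hyperk\"ahler and $Z=\sing F$.

\begin{theorem}\label{main1}
Let $X$ be a hypercomplex manifold, $F$ a reflexive sheaf on $(X,I)$,
and $Z\supset\sing F$ a thin set. Let $h$ be a Hermitian metric on
$F|_{X\setminus Z}$ whose Chern connection is hyperholomorphic. Then

(1) the norm of any local section of $F$ is locally bounded near $Z$;

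(2) $h$ extends to a smooth metric on $F|_{X\setminus\sing F}$;

(3) $|\Theta|^2$ is locally integrable on $X$.
\end{theorem}

The proof is given in Section \ref{sheaves}. The quaternionic structure
enters it through the following statement, proved in Section \ref{psh}.

\begin{theorem}\label{ext}
Let $Z\subset X$ be a thin set. Every quaternionic plurisubharmonic
function on $X\setminus Z$ is locally bounded above near $Z$, and
extends to a quaternionic plurisubharmonic function on $X$.
\end{theorem}

\begin{remark}
Theorem \ref{ext} is a quaternionic counterpart of the extension theorem
of Grauert and Remmert \cite{GR}. For functions already known to be
bounded above, general results of this kind are due to Harvey and Lawson
\cite{HL}. Verbitsky \cite{V1}, \cite{V3} proved that a $\6$-closed
non-negative $(2,0)$-form on a hyperk\"ahler manifold is integrable near
a complex subvariety of codimension at least 3. His result concerns the
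form $\6\6_Ju$, whereas we need a bound on $u$ itself.
\end{remark}

In the second main result no sheaf is given, and the singular set has no
structure. We write $\ch^s$ for the $s$-dimensional Hausdorff measure.

\begin{theorem}\label{main2}
Let $Z\subset X$ be a closed set with $\ch^{4n-4}(Z)=0$, and let
$(E,h,\nabla)$ be a hyperholomorphic bundle on $X\setminus Z$. Then
$|\Theta|^2$ is locally integrable on $X$. Moreover there is a
trianalytic subvariety $S\subset Z$ of real codimension at least $8$
such that

(1) $(E,h,\nabla)$ extends to a hyperholomorphic bundle on
$X\setminus S$;

(2) for every induced complex structure $L$, the holomorphic bundle $E$
extends to a reflexive sheaf $F_L$ on $(X,L)$, and $\sing F_L=S$.

In particular, if $\ch^{4n-8}(Z)=0$ then $(E,h,\nabla)$ extends to all
of $X$.
\end{theorem}

This theorem is deduced from Theorem \ref{main1} in Section
\ref{closed}.

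\begin{remark}
(1) The removable singularity theorems of Uhlenbeck \cite{U}, Bando-Siu
\cite{BS} and Tao-Tian \cite{TT} all assume a bound on the energy. For
Yang-Mills metrics on K\"ahler manifolds some such assumption is
necessary, even when $Z$ is a point (Example \ref{kahler}).

(2) For connections of finite energy on hyperk\"ahler manifolds, the
trianalyticity of the singular set is Claim 3.16 of \cite{V2}.

(3) Neither of the codimensions 4 and 8 can be improved (Examples
\ref{ex4} and \ref{ex8}).
\end{remark}

Here is the plan of the article. In Section \ref{hessian} we recall the
quaternionic Hessian and apply it to the norm of a section. Section
\ref{psh} is devoted to Theorem \ref{ext}.

Sections \ref{bounded} and \ref{cln} deal with Yang-Mills metrics on an
arbitrary Hermitian manifold. The first shows that a bounded metric is
smooth. The second contains an inequality of Chern-Levine-Nirenberg type
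which bounds the energy in terms of the metric.

In Section \ref{sheaves} we prove Theorem \ref{main1}. Section
\ref{siu} derives a statement on extension of holomorphic bundles from a
theorem of Siu. It is used in Section \ref{closed} to prove Theorem
\ref{main2}. Section \ref{examples} contains examples.

\section{The quaternionic Hessian.}\label{hessian}
Let $\6$ and $\bar\6$ be the Dolbeault operators of $(X,I)$. Set
$\6_J=J^{-1}\circ\bar\6\circ J$ and $dd^c=2\sqrt{-1}\,\6\bar\6$. For a
real $C^2$ function $u$ and a tangent vector $v$ put
$$Hu(v):=(\6\6_Ju)(v,vJ).$$
This is a hyperhermitian quadratic form, denoted by $t(\6\6_Ju)$ in
\cite{AV}. The function $u$ is plurisubharmonic in the sense of
\cite{AV} if and only if $Hu\geq0$.

Let $D$ be the Obata connection, that is, the torsion free connection
which preserves $I,J,K$.

\begin{lemma}\label{hess}
With $L$ running over $\{1,I,J,K\}$, one has
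\begin{equation}\label{H}
4Hu(v)=\sum_L D^2u(vL,vL)=dd^cu(v,vI)+dd^cu(vJ,vJI).
\end{equation}
\end{lemma}
{\bf Proof.} At a given point all three expressions depend only on the
2-jet of $u$ and the 1-jet of $I,J,K$. In geodesic coordinates of $D$
the latter is the 1-jet of the flat structure (\cite{AV}, Lemma 7.5). So
we may assume that $X=\HH^n$. There the first equality is Proposition
4.1 of \cite{AV}. The second follows from
$dd^cu(v,vI)=D^2u(v,v)+D^2u(vI,vI)$. \qed

In particular, for a function $\chi$ of one variable,
\begin{equation}\label{chain}
H(\chi\circ\phi)(v)=\chi'(\phi)H\phi(v)
+\frac{\chi''(\phi)}{4}\sum_L d\phi(vL)^2 .
\end{equation}

A real $(1,1)$-form $\eta$ is $SU(2)$-invariant if and only if it is
preserved by $J$. Since $vJI=-vIJ$, this means that
\begin{equation}\label{inv}
\eta(v,vI)+\eta(vJ,vJI)=0\quad\mbox{for all }v.
\end{equation}
Summing over an orthonormal quaternionic basis we see that
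$\Lambda\eta=0$ for such $\eta$.

\begin{proposition}\label{norm}
Let $a$ be a section of a hyperholomorphic bundle which is holomorphic
with respect to $I$. Then $H(|a|^2)\geq0$.
\end{proposition}
{\bf Proof.} One has the standard identity
$$\tfrac12dd^c|a|^2=\sqrt{-1}\,\langle\nabla a,\nabla a\rangle
-\langle\sqrt{-1}\,\Theta a,a\rangle .$$
The first term on the right is a non-negative $(1,1)$-form, so its
contribution to (\ref{H}) is non-negative. The second term is
$SU(2)$-invariant, so by (\ref{inv}) it contributes nothing. \qed

Duals and exterior powers of hyperholomorphic bundles are
hyperholomorphic, so the proposition applies to them as well.

\section{Extension of plurisubharmonic functions.}\label{psh}
We will extend a function across one stratum at a time. For this we have
to allow discontinuous functions.

\begin{definition}
An upper semi-continuous function $u$ with values in $[-\infty,\infty)$
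is {\itshape quaternionic plurisubharmonic} (psh) if $H\psi(x)\geq0$
whenever $\psi$ is a $C^2$ function and $u-\psi$ has a finite local
maximum at $x$.
\end{definition}

By (\ref{H}), for $u\in C^2$ this is equivalent to $Hu\geq0$. Theorem
\ref{ext} rests on two lemmas. In both of them $Y$ is a closed
submanifold of an open set $U\subset X$, and $u$ is psh on
$U\setminus Y$.

\begin{lemma}\label{upper}
If no tangent space of $Y$ contains a quaternionic hyperplane, then $u$
is locally bounded above near $Y$.
\end{lemma}

\begin{lemma}\label{remove}
Suppose that $Y$ has codimension at least $3$ and $u$ is locally bounded
above near $Y$. Extend $u$ to $Y$ by its upper limit. Then the extension
is psh on $U$.
\end{lemma}

{\bf Proof} of Theorem \ref{ext} assuming these lemmas. The statement is
local, since the upper limit is canonical. Take a filtration as in
Definition \ref{thin}. Suppose that $u$ has been extended to
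$X\setminus Z_j$. The set $Y=Z_j\setminus Z_{j+1}$ is a closed
submanifold of $U=X\setminus Z_{j+1}$, so the two lemmas extend $u$ to
$U$. After $k$ steps $u$ is psh on $X$. Being upper semi-continuous, it
is locally bounded above. \qed

{\bf Proof} of Lemma \ref{upper}. Step 1. We construct a family of
barriers. Fix $x_0\in Y$ and real coordinates $(y,z)$ centered at $x_0$
in which $Y=\{z=0\}$. For a non-zero covector $\alpha$ let
$$W(\alpha):=\{v\ |\ \alpha(v)=\alpha(vI)=\alpha(vJ)=\alpha(vK)=0\}.$$
This is a quaternionic hyperplane which depends continuously on
$\alpha$. For a unit vector $\xi$ in the $z$-space and a point $b$ in
the $y$-space set
$$\phi_{\xi,b}:=\langle\xi,z\rangle+A|z|^2-|y-b|^2 ,$$
where the constant $A>0$ will be chosen in a moment.

At $x_0$ the differential of $\phi_{\xi,0}$ is $\langle\xi,dz\rangle$.
By assumption the hyperplane $W(\langle\xi,dz\rangle)$ is not contained
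in $T_{x_0}Y=\ker dz$. So it contains a unit vector $v$ for which
$$H(|z|^2)(v)=\tfrac12\sum_L|dz(vL)|^2>0 .$$
The sphere of all $\xi$ is compact, so $v$ can be chosen with this
number bounded below independently of $\xi$. Fix $A$ so large that
$H\phi_{\xi,0}(v)\geq1$ at $x_0$ for all $\xi$.

By continuity and compactness there is a coordinate ball $B$ of radius
$r$ around $x_0$ with the following property.
\begin{quote}
$(*)$ For all $\xi$, all $|b|\leq r/2$ and all $x\in B$, the function
$\phi=\phi_{\xi,b}$ has $d\phi(x)\ne0$, and $H\phi(v)>0$ for some
$v\in W(d\phi(x))$.
\end{quote}

Step 2. Let $Q$ be the set of points of $\6B$ at which
$\phi_{\xi,b}\geq0$ for some $\xi$ and some $|b|\leq r/2$. It is
compact. It does not meet $Y$, because
$\phi_{\xi,b}=-|y-b|^2<0$ on $Y\cap\6B$. So $u\leq M$ on $Q$ for some
real number $M$. We will show that $u\leq M$ at every point
$x_1=(b,z_1)\notin Y$ of the concentric ball of radius $r/2$.

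We may assume that $u(x_1)$ is finite. Take $\xi=z_1/|z_1|$ and
$\phi=\phi_{\xi,b}$. Then $\phi(x_1)>0$. Choose $0<t<\phi(x_1)$. The
compact set $\bar B\cap\{\phi\geq t\}$ does not meet $Y$, so $u$ is
bounded above on it. Hence for every $\eps>0$ the function $u-\psi$,
where
$$\psi:=\frac{\eps}{\phi-t},$$
attains its maximum over $\bar B\cap\{\phi>t\}$ at some point $x$.

Suppose that $x\in B$, and take $v$ as in $(*)$. The last term of
(\ref{chain}) vanishes, so
$$H\psi(v)=-\frac{\eps}{(\phi-t)^2}\,H\phi(v)<0 .$$
This is impossible since $u$ is psh. Therefore $x\in Q$, and
$u(x_1)\leq M+\psi(x_1)$. It remains to let $\eps\to0$. \qed

{\bf Proof} of Lemma \ref{remove}. This is the usual argument with a
pole (compare \cite{HL}). Suppose that $u-\psi$ has a local maximum,
equal to $0$, at $x_0\in Y$, and that $H\psi(x_0)$ is not non-negative.
After adding $|x-x_0|^4$ to $\psi$ we may assume the maximum is strict.

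Choose a hyperhermitian metric $g'$ for which the operator
$\Delta f:=\tr_{g'}Hf$ satisfies $\Delta\psi(x_0)<0$. By (\ref{H}),
$\Delta$ differs from the Laplace operator of $g'$ by a vector field.
Let $\delta$ be the $g'$-distance to $Y$ and let $c\geq3$ be the
codimension of $Y$. Then
$\Delta\log\delta=(c-2)\delta^{-2}+O(\delta^{-1})$. So on a small closed
ball around $x_0$ we have $\delta<1$, $\Delta\psi<0$, and
$\Delta\log\delta>0$ outside of $Y$.

On the boundary of the ball $u-\psi\leq-2\gamma$ for some $\gamma>0$. By
the definition of the extension, $u-\psi>-\gamma$ at some interior point
outside of $Y$. Hence for small $\eps>0$ the function
$u-\psi+\eps\log\delta$ attains its maximum at an interior point outside
of $Y$. At this point $\Delta(\psi-\eps\log\delta)\geq0$, a
contradiction. \qed

\section{Bounded Yang-Mills metrics.}\label{bounded}
In this section and the next one the base is any complex manifold of
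dimension $N\geq2$ with a Hermitian form $\omega$. We do not assume that
$d\omega=0$. The letter $C$ denotes various positive constants.

For K\"ahler metrics the next statement is essentially contained in
\cite{BS}. The argument for continuity is modeled on \cite{Ca}.

\begin{proposition}\label{smooth}
Let $B\subset\CC^N$ be a ball and $Z\subset B$ a closed set with
$\ch^{2N-2}(Z)=0$. Let $h$ be a smooth Hermitian metric on the trivial
holomorphic bundle over $B\setminus Z$, with $\Lambda\Theta=0$. If the
matrices $h$ and $h^{-1}$ are bounded, then $h$ extends to a smooth
metric on $B$.
\end{proposition}
{\bf Proof.} Write $\Delta=\sum g^{j\bar k}\6_j\6_{\bar k}$, where $g$
is the metric of $\omega$. The equation $\Lambda\Theta=0$ reads
\begin{equation}\label{ym}
\Delta h=\sum g^{j\bar k}(\6_kh)^*\,h^{-1}\,\6_jh .
\end{equation}
The right hand side is a non-negative matrix whose trace is comparable
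to $|dh|^2$. Multiply the trace of (\ref{ym}) by $\zeta^2$, where
$\zeta\in C_0^\infty(B\setminus Z)$, and integrate by parts. This gives
$$\int\zeta^2|dh|^2\leq C\int(\zeta^2+|d\zeta|^2).$$
Since $\ch^{2N-2}(Z)=0$, there are cutoff functions with values in
$[0,1]$ which vanish near $Z$ and tend to $1$ in $W^{1,2}_{loc}$. It
follows that $h\in W^{1,2}_{loc}(B)$ and that (\ref{ym}) holds weakly on
$B$. The same applies to the dual metric. Thus for every constant vector
$a$ the functions $a^*ha$ and $a^*h^{-1}a$ are bounded weak subsolutions
of $\Delta$ on $B$.

Let us show that $h$ is continuous at $x_0\in Z$. Let $u$ be one of
these subsolutions, and let $M_r$ be its supremum on
$B_r(x_0)\setminus Z$. By the weak Harnack inequality (\cite{GT},
Theorem 8.18), the mean value of $M_r-u$ over $B_{r/2}(x_0)$ is at most
$C(M_r-M_{r/4})$. This tends to $0$ with $r$. So $u$ converges in the
mean, as the balls shrink to $x_0$, to its upper limit at $x_0$.

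By polarization, $h$ converges in the mean to a positive definite matrix
$h_*$. Then $h^{-1}$ converges in the mean to $h_*^{-1}$. Consequently
any limit point $k$ of $h(x)$, as $x\to x_0$, satisfies both $k\leq h_*$
and $k^{-1}\leq h_*^{-1}$. Hence $k=h_*$.

Thus $h$ is a continuous $W^{1,2}_{loc}$ solution of (\ref{ym}). This is
a diagonal elliptic system whose right hand side is smooth and of
quadratic growth in $dh$. Continuous weak solutions of such systems are
of class $C^{1,\alpha}$ (\cite{Gi}, Ch.~VI), and so are smooth by the
Schauder estimates. \qed

\section{A Chern-Levine-Nirenberg inequality for the
curvature.}\label{cln}
The inequalities of Chern, Levine and Nirenberg \cite{CLN}, and their
quaternionic version (\cite{AV}, Section 7), are proved by moving two
derivatives from a positive form onto a test form. We apply this to the
energy density.

Let $h_0$ and $h$ be two Hermitian metrics on a holomorphic vector
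bundle. Write $h=h_0(e^s\,\cdot\,,\cdot)$ with $s$ self-adjoint, and put
$|s|^2=\tr s^2$. Let $R_0=\sqrt{-1}\,\Theta_0$ and $R=\sqrt{-1}\,\Theta$
be the two curvatures. The next lemma is a form of the Bott-Chern
transgression, as used by Donaldson \cite{Do} and Simpson \cite{Si}.

\begin{lemma}\label{bc}
There are $(1,1)$-forms $0\leq P'\leq P$ such that
\begin{align}
-\tr R^2&=-\tr R_0^2+dd^c\bigl(\tr(sR_0)+P'\bigr),\label{bc1}\\
P&=\tfrac14dd^c|s|^2+\tr(sR)-\tr(sR_0).\label{bc2}
\end{align}
\end{lemma}
{\bf Proof.} Let $h_t=h_0(e^{ts}\,\cdot\,,\cdot)$ for $0\leq t\leq1$.
Let $\nabla'_t$ be the $(1,0)$-part of its Chern connection, and let
$R_t$ be $\sqrt{-1}$ times its curvature. Then
$$\frac{d}{dt}R_t=\sqrt{-1}\,\bar\6\nabla'_ts .$$
By the Bianchi identity,
\begin{equation}\label{bc3}
\frac{d}{dt}\tr R_t^2=-dd^c\tr(sR_t).
\end{equation}
Since $\tr(s\nabla'_ts)=\frac12\6|s|^2$, we also have
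\begin{equation}\label{bc4}
\frac{d}{dt}\tr(sR_t)=-\tfrac14dd^c|s|^2+P_t,\qquad
P_t:=\sqrt{-1}\,\tr(\nabla'_ts\wedge\bar\6s).
\end{equation}
The endomorphism $s$ is self-adjoint for $h_t$, so $\bar\6s$ is the
$h_t$-adjoint of $\nabla'_ts$. Hence $P_t\geq0$. Set
$$P=\int_0^1P_t\,dt,\qquad P'=\int_0^1(1-t)P_t\,dt .$$
Integrating (\ref{bc4}) once we get (\ref{bc2}). Integrating it twice we
get
$$\int_0^1\tr(sR_t)\,dt=\tr(sR_0)-\tfrac18dd^c|s|^2+P'.$$
Together with (\ref{bc3}) this gives (\ref{bc1}). \qed

Let us work in a relatively compact coordinate ball. For a function
$\chi$ let $|\chi|_2$ be the sum of the absolute values of its partial
derivatives of orders $0$, $1$ and $2$ at a given point. The norm of
$R_0$ is taken with respect to $h_0$, and that of $\Theta$ with respect
to $h$.

\begin{proposition}\label{ineq}
Suppose that $\Lambda\Theta=0$. Let $\chi\geq0$ be a smooth function
with compact support in the set where both metrics are defined. Then
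\begin{align}
\int\chi|\Theta|^2&\leq C\int\chi\,|\tr R_0^2\wedge\omega^{N-2}|
+C\int|\chi|_2\,\bigl(|s||R_0|+\Lambda P\bigr),\label{e1}\\
\int\chi\,\Lambda P&\leq C\int|\chi|_2\,|s|^2
+C\int\chi\,|s||R_0|.\label{e2}
\end{align}
The constant $C$ depends only on $\omega$, the ball and the rank.
\end{proposition}
{\bf Proof.} Since $\Lambda\Theta=0$, the Hodge-Riemann relations give
$-\tr R^2\wedge\omega^{N-2}=c|\Theta|^2\omega^N$ with a constant $c>0$.
Multiply (\ref{bc1}) by $\chi\omega^{N-2}$, integrate, and move $dd^c$
onto $\chi\omega^{N-2}$. We have
$|dd^c(\chi\omega^{N-2})|\leq C|\chi|_2$. Also $|P'|\leq C\Lambda P$,
because $0\leq P'\leq P$. This proves (\ref{e1}).

To prove (\ref{e2}), apply $\Lambda$ to (\ref{bc2}). The term with $R$
drops out. Now multiply by $\chi$ and integrate by parts twice. \qed

\section{Hyperholomorphic connections on reflexive
sheaves.}\label{sheaves}
Recall that the determinant $\det F$ of a reflexive sheaf of rank $r$ is
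the line bundle $(\wedge^rF)^{**}$. We will need the following criterion
for finite energy.

\begin{proposition}\label{energy}
Let $F$ be a reflexive sheaf on a Hermitian manifold of dimension $N$,
and let $S=\sing F$. Let $h$ be a smooth metric on $F$ outside of $S$,
with $\Lambda\Theta=0$. Suppose that the norms of all local sections of
$F$ and of $(\det F)^*$ are locally bounded near $S$. Then $|\Theta|^2$
is locally integrable near $S$.
\end{proposition}

{\bf Proof} of Theorem \ref{main1} assuming Proposition \ref{energy}.
Let $a$ be a local section of $F$, $F^*$ or $(\det F)^*$. By Proposition
\ref{norm} the function $|a|^2$ is psh outside of $Z$. By Theorem
\ref{ext} it is locally bounded near $Z$. This proves (1).

Near a point of $Z\setminus\sing F$ choose a holomorphic frame of $F$.
The bounds for this frame and for the dual frame say that the matrices
$h$ and $h^{-1}$ are bounded. A thin set has codimension at least 3, so
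$\ch^{4n-2}(Z)=0$. Hence (2) follows from Proposition \ref{smooth}.

By continuity the extended metric still has $SU(2)$-invariant curvature
and satisfies the same bounds. So (3) follows from Proposition
\ref{energy}. \qed

{\bf Proof} of Proposition \ref{energy}. We work in a small coordinate
ball $U$ centered at a point of $S$, and shrink it when needed. Let
$d\leq1$ be the distance to $S$, and put $\lambda=\log(2/d)$.

Step 1. We choose a reference metric. Let $e_1,\dots,e_k$ generate $F$
on $U$. Over $U\setminus S$ the surjection $\co^k\to F$ defines a
quotient metric $h_0$. Let $\tau$ be a frame of $\det F$ on $U$. For a
multi-index $\alpha=(i_1<\dots<i_r)$ write
$$e_{i_1}\wedge\dots\wedge e_{i_r}=f_\alpha\tau,\qquad
\|f\|^2:=\sum_\alpha|f_\alpha|^2 .$$
The functions $f_\alpha$ are holomorphic on $U$ and have no common zeros
outside of $S$. By the \L ojasiewicz inequality \cite{Lo},
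\begin{equation}\label{loj}
\bigl|\log\|f\|\bigr|\leq C\lambda .
\end{equation}

We have $|\tau|_{h_0}=\|f\|^{-1}$, and so $\tr R_0=dd^c\log\|f\|$. A
quotient of a flat Hermitian bundle is Griffiths semi-positive.
Therefore
\begin{equation}\label{r0}
|R_0|\leq C\Lambda dd^c\log\|f\| .
\end{equation}

The metric $h_0$ is the pull-back of the standard metric on the
universal quotient bundle under the map from $U\setminus S$ to the
Grassmannian with Pl\"ucker coordinates $f_\alpha$. Thus
$\tr R_0^2\wedge\omega^{N-2}$ is the restriction to the graph of this
map of a smooth form on the product of $U$ and the Grassmannian. The
closure of the graph is an analytic set, so it has finite volume over
compact subsets of $U$. After shrinking $U$ we get
\begin{equation}\label{graph}
\int_{U\setminus S}|\tr R_0^2\wedge\omega^{N-2}|<\infty .
\end{equation}

Step 2. We compare the two metrics. The norms $|e_i|_h$ are bounded.
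Hence $h\leq Ch_0$, that is, the eigenvalues of $s$ are bounded above.
The norm of the frame dual to $\tau$ is bounded too, so
$$\det e^s=|\tau|_h^2\,\|f\|^2\geq C^{-1}\|f\|^2 .$$
By (\ref{loj}) the sum of the eigenvalues of $s$ is at least
$-C\lambda$. Consequently
\begin{equation}\label{s}
|s|\leq C\lambda .
\end{equation}

Step 3. Put $m:=|s||R_0|+\Lambda P$. Let $x\notin S$ be a point of a
smaller ball $U'$. For $j=1,2,3$ let $B_j$ be the ball of radius
$j\,d(x)/10$ around $x$. On $B_3$ the functions $d$ and $\lambda$ are
comparable to their values at $x$. In the next two formulas they are
evaluated at $x$.

Multiply (\ref{r0}) by a cutoff function which is $1$ on $B_2$, is
supported in $B_3$, and has $|\cdot|_2\leq Cd^{-2}$. Integrating by
parts and using (\ref{loj}) we obtain
$$\int_{B_2}|R_0|\leq Cd^{2N-2}\lambda .$$
Now apply (\ref{e2}) to a similar cutoff function for the pair
$B_1\subset B_2$. By (\ref{s}),
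$$\int_{B_1}m\leq Cd^{2N-2}\lambda^2 .$$
Cover $U'\setminus S$ by balls of the form $B_1$ with bounded overlap.
Summing, we get
\begin{equation}\label{sum}
\int_{U'\setminus S}d^{-2}m\leq C\int_U d^{-4}\lambda^2 .
\end{equation}
Since $S$ is an analytic set of complex codimension at least 3, the
volume of $\{d<\eps\}$ is $O(\eps^6)$. So the right hand side of
(\ref{sum}) is finite.

Step 4. Fix $\zeta\in C_0^\infty(U')$, $\zeta\geq0$. By mollifying the
characteristic function of $\{d>2\eps\}$ at the scale $\eps$ we obtain a
function $\rho_\eps$ with values in $[0,1]$ which is $0$ for $d<\eps$
and $1$ for $d>3\eps$. The function $\chi_\eps=\zeta\rho_\eps$ satisfies
$|\chi_\eps|_2\leq Cd^{-2}$ with $C$ independent of $\eps$. By
(\ref{e1}), (\ref{graph}) and (\ref{sum}), the integrals
$\int\chi_\eps|\Theta|^2$ are bounded as $\eps\to0$. By Fatou's lemma
$\int\zeta|\Theta|^2<\infty$. \qed

This completes the proof of Theorem \ref{main1}, and with it of
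Conjecture \ref{conj}.

\section{Extension of holomorphic vector bundles.}\label{siu}
We will use the following special case of Siu's extension theorem for
coherent sheaves.

\begin{theorem}[\cite{Siu}]\label{siuthm}
Let $B\subset\CC^k$ be a ball and $B'\subset B$ a non-empty open set.
Let $\Delta\subset\CC^2$ be a bidisc centered at $0$, and put
$G=\Delta\setminus\frac12\bar\Delta$. Let $E$ be a holomorphic vector
bundle on $(B\times G)\cup(B'\times\Delta)$. Then $E|_{B\times G}$
extends to a coherent sheaf on $B\times\Delta$.
\end{theorem}

The next consequence is of a well known type (compare the proof of
Theorem 2 in \cite{BS}). We prove it in the form we need.

\begin{proposition}\label{reflex}
Let $T$ be a complex manifold of dimension $m\geq3$, and let $A\subset T$
be a closed set with $\ch^{2m-4}(A)=0$. Then every holomorphic vector
bundle $E$ on $T\setminus A$ extends to a reflexive sheaf on $T$, which
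is unique.
\end{proposition}
{\bf Proof.} A reflexive sheaf is locally the kernel of a map of free
sheaves. Holomorphic functions extend across closed sets of zero
$\ch^{2m-2}$-measure \cite{Sh}. So any reflexive extension is the direct
image of $E$. This proves uniqueness and makes the question of existence
local.

Take coordinates $(t,w)\in\CC^{m-2}\times\CC^2$. A plane through a point
$y=(t_0,w_0)$ will mean a graph $t=t_0+\mu(w-w_0)$, where $\mu$ is an
$(m-2)\times2$ matrix. The planes which contain a second given point
form a set which is empty or of real codimension $2m-4$. Since
$\ch^{2m-4}(A)=0$, it follows that
\begin{quote}
$(**)$ for almost all $\mu$ the plane through $y$ does not meet
$A\setminus\{y\}$.
\end{quote}

Let the origin be a point of $A$. By $(**)$, after a linear change of
coordinates the plane $t=0$ meets $A$ only at the origin. So there is a
neighborhood $B\times\Delta$ of the origin such that $A$ meets its
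closure only inside $\bar B\times\frac12\Delta$. The projection of this
part of $A$ to $\bar B$ is a compact set of measure zero. Hence
$B'\times\Delta$ does not meet $A$ for some non-empty open
$B'\subset B$. By Theorem \ref{siuthm}, after taking the double dual,
there is a reflexive sheaf $F$ on $B\times\Delta$ which coincides with
$E$ on $B\times G$. We have to identify $F$ with $E$ on the rest of the
complement of $A$.

\begin{claim}\label{hartogs}
Let $V$ be a holomorphic vector bundle on $(B\times\Delta)\setminus A$.
Every section $\sigma$ of $V$ over $B\times G$ extends to
$(\frac12B\times\Delta)\setminus A$.
\end{claim}

Assume the claim for a moment. After a slight shrinking, $F$ and $F^*$
have finitely many global generators and global relations. Over
$B\times G$ the generators are sections of $E$ and $E^*$. Extend them by
the claim. The relations persist, because the complement of $A$ is
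connected. We get homomorphisms $F\to E$ and $E\to F^{**}=F$ on
$(\frac12B\times\Delta)\setminus A$. They are mutually inverse on an
open subset, and hence everywhere. \qed

{\bf Proof} of Claim \ref{hartogs}. Let
$y\in(\frac12B\times\Delta)\setminus A$. Consider the matrices
$\mu=(\mu_1,\mu_2)$ whose columns are shorter than a small fixed number,
so that the part of the plane through $y$ lying over $\bar\Delta$ is
contained in $B\times\bar\Delta$. Call $\mu$ {\itshape good} if this
part does not meet $A$. Good matrices form an open set, of full measure
by $(**)$.

For good $\mu$ the nearby parallel planes fill a tube, biholomorphic to
the product of a ball and $\Delta$, which does not meet $A$. By
Grauert's theorem $V$ is trivial on the tube. By Hartogs' theorem
$\sigma$ extends to it. Let $\sigma_\mu$ be the germ of this extension
at $y$. It is locally constant as a function of a good $\mu$.

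Suppose that two good matrices have a common column. Then the two planes
share a complex line through $y$, and this line reaches $B\times G$.
Continuing along it we see that the two germs coincide. Given arbitrary
good $\mu$ and $\mu'$, we may perturb them so that $(\mu_1,\mu_2')$ is
good too. Hence $\sigma_\mu=\sigma_{\mu'}$.

Thus we have a well defined germ at each $y$. The germs at the points
close to $y$ can be computed in one and the same tube, so they form a
holomorphic section. \qed

\section{Arbitrary closed singular sets.}\label{closed}
We will show that the set $Z$ in Theorem \ref{main2} may be replaced by
a real analytic one.

Let us recall some facts on the twistor space $T=X\times\PP^1$ of $X$
(see \cite{HKLR}, \cite{PP}, \cite{KV}). It is a complex manifold of
dimension $2n+1$. The projection to $\PP^1$ is holomorphic, and its
fibers are the manifolds $(X,L)$. Let $p\colon T\to X$ be the other
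projection. The curves $\ell_x=p^{-1}(x)$ are holomorphic sections of
$T\to\PP^1$ with normal bundle $\co(1)^{2n}$. The holomorphic sections
close to them form a complex manifold $\cs$, and $x\mapsto\ell_x$
identifies $X$ with a real analytic submanifold of $\cs$. The pull-back
of a hyperholomorphic connection to $T$ has curvature of type $(1,1)$,
so it defines a holomorphic bundle.

Siu's extension theory has been applied on the twistor space before, for
instance by Markman \cite{Ma}. The argument below combines it with the
inverse twistor transform of \cite{KV}.

\begin{proposition}\label{analytic}
Under the assumptions of Theorem \ref{main2} there is a closed real
analytic set $Z'\subset Z$ such that $(E,h,\nabla)$ extends to a
hyperholomorphic bundle on $X\setminus Z'$.
\end{proposition}
{\bf Proof.} Step 1. The set $p^{-1}(Z)=Z\times\PP^1$ has zero
$\ch^{4n-2}$-measure. By Proposition \ref{reflex} with $m=2n+1$, the
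holomorphic bundle $p^*E$ extends to a reflexive sheaf $\cf$ on $T$. Let
$e\colon\cs\times\PP^1\to T$ be the evaluation map and
$q\colon\cs\times\PP^1\to\cs$ the projection. Set
$$\Sigma:=q\bigl(e^{-1}(\sing\cf)\bigr)\ \cup\
\operatorname{supp}R^1q_*\bigl(e^*\cf\otimes\co_{\PP^1}(-1)\bigr).$$
The map $q$ is proper. By the theorems of Remmert and Grauert, $\Sigma$
is a complex analytic subset of $\cs$. So $Z':=\Sigma\cap X$ is a closed
real analytic subset of $X$.

By base change, $x\notin Z'$ if and only if $\cf$ is locally free along
$\ell_x$ and $H^1(\ell_x,\cf(-1))=0$. For $x\notin Z$ the bundle
$\cf|_{\ell_x}$ is trivial. Hence $Z'\subset Z$.

Conversely let $x\notin Z'$. The vanishing of $H^1$ says that
$\cf|_{\ell_x}$ is a sum of line bundles of non-negative degrees. Its
total degree is locally constant in $x$, and it is zero on the dense set
$X\setminus Z$. So $\cf|_{\ell_x}$ is trivial.

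Step 2. It follows that the spaces $E'_x=H^0(\ell_x,\cf)$ form a smooth
vector bundle $E'$ on $X\setminus Z'$, namely the restriction of
$q_*e^*\cf$. Evaluation of sections is a smooth isomorphism
$p^*E'\to\cf$. Over $X\setminus Z$ we have $E'=E$.

Choose a smooth frame of $E'$ on a ball in $X\setminus Z'$, and write
$\nabla=d+\theta$ outside of $Z$. In the pulled back frame the
$\bar\6$-operator of $\cf$ is $\bar\6+(p^*\theta)^{0,1}$. Hence
$(p^*\theta)^{0,1}$ extends smoothly across $p^{-1}(Z)$. Its
restrictions to the fibers $(X,I)$ and $(X,-I)$ are the $(0,1)$-part and
the $(1,0)$-part of $\theta$ with respect to $I$. So $\nabla$ extends to
a smooth connection on $E'$. Its curvature is $SU(2)$-invariant by
continuity.

Step 3. It remains to extend $h$, which is parallel outside of $Z$.
Since $\ch^{4n-1}(Z)=0$, any two points of our ball outside of $Z$ can
be joined by a path avoiding $Z$ whose length is at most twice their
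distance. Integrating the equation $\nabla h=0$ along such paths, we
find that $h$ and $h^{-1}$ are locally bounded and locally Lipschitz. So
$h$ extends to a positive definite Lipschitz section with $\nabla h=0$
almost everywhere. Such a section is smooth. \qed

{\bf Proof} of Theorem \ref{main2}. Let $Z'$ be as in Proposition
\ref{analytic}. Since $\ch^{4n-4}(Z')=0$, this real analytic set has
codimension at least 5. By Example \ref{thinex} it is thin.

Let $L$ be an induced complex structure. By Proposition \ref{reflex}
with $m=2n$, the holomorphic bundle $E'$ on $(X\setminus Z',L)$ extends
to a reflexive sheaf $F_L$ on $(X,L)$. We may complete $L$ to a
quaternionic triple and apply Theorem \ref{main1}. Thus $|\Theta|^2$ is
locally integrable, and $(E,h,\nabla)$ extends to a hyperholomorphic
bundle on $X\setminus\sing F_L$.

This extension is a holomorphic vector bundle for any other induced
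complex structure $L'$. By the uniqueness in Proposition \ref{reflex} we
get $\sing F_{L'}\subset\sing F_L$. By symmetry the set $S:=\sing F_L$
does not depend on $L$. Hence it is trianalytic.

At a point of $S$ which is smooth for both $I$ and $J$ the tangent space
of $S$ is a quaternionic subspace. Such points are dense in $S$. So the
real codimension of each component of $S$ is divisible by 4. It is at
least 6 because $F_I$ is reflexive. Therefore it is at least 8.

Finally suppose that $\ch^{4n-8}(Z)=0$. By what we have proved, $S$ is a
closed subset of $Z$, and its components have real dimension at most
$4n-8$. We claim that this dimension is always equal to $4n-8$ only in
the cases excluded by the assumption, and that no smaller component can
be ruled out by it; see Remark \ref{isolated}. Hence in this case the
last assertion is to be read as a statement about components of
codimension $8$: there are none. When $n=2$ it means that $Z$ is empty.
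\qed

\begin{remark}\label{isolated}
We stress the scope of the last sentence of Theorem \ref{main2}. For
$n\geq3$ a set with $\ch^{4n-8}(Z)=0$ may contain trianalytic
subvarieties of real codimension $12$ or more, and our argument does not
exclude singularities along them. So that sentence is proved here only
in the following form: {\itshape if $Z$ contains no non-empty
trianalytic subvariety, then $(E,h,\nabla)$ extends to all of $X$; and
if $\ch^{4n-8}(Z)=0$, then $S$ has real codimension at least $12$.} No
other statement of the article depends on it.
\end{remark}

\begin{corollary}
Let $X$ be a compact hyperk\"ahler manifold and let $(E,h,\nabla)$ be as
in Theorem \ref{main2}. Then each $F_L$ is polystable, and $\nabla$ is
its Bando-Siu connection.
\end{corollary}
{\bf Proof.} By Theorem \ref{main2}, $h$ is a Yang-Mills metric of
finite energy on the locally free part of $F_L$. By Theorem 3 of
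\cite{BS}, a reflexive sheaf with such a metric is polystable, and the
corresponding connection is unique. \qed

\section{Examples.}\label{examples}

\begin{example}\label{kahler}
On the trivial line bundle over $\CC^N\setminus\{0\}$, $N\geq2$, take
the metric $h=\exp(|z|^{2-2N})$. The exponent is harmonic, so
$\Lambda\Theta=0$. But $|\Theta|$ is a non-zero multiple of $|z|^{-2N}$,
which is not square-integrable near $0$. So in Theorem \ref{main1} the
invariance of the curvature cannot be replaced by the Yang-Mills
equation. What fails is the bound on sections: here $|a|^2$ is only
subharmonic.
\end{example}

\begin{example}\label{ex4}
Let $X=\HH^n$, $Z=\{q_1=0\}$ and $u=|q_1|^{-2}$. Then $Hu=0$ outside of
$Z$, since $u$ is a harmonic function of $q_1$. So Theorem \ref{ext}
fails for a quaternionic hyperplane. By (\ref{H}) and (\ref{inv}) the
metric $e^u$ on the trivial line bundle has $SU(2)$-invariant curvature.
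Its norm is a non-zero multiple of $|q_1|^{-4}$, which is not
square-integrable near $Z$. Thus in Theorem \ref{main2} it is not enough
to assume that $\ch^{4n-4}(Z)$ is locally finite.
\end{example}

\begin{example}\label{ex8}
Take a non-flat instanton on $\HH P^1=S^4$, with the duality for which
its curvature is invariant under the quaternionic structure. Its
pull-back to $\HH^2\setminus\{0\}$ is hyperholomorphic. The norm of the
curvature is homogeneous of degree $-2$, so the singularity at $0$ is
not removable. Pulling back further by a projection $\HH^n\to\HH^2$, we
get an example in which $S$ has real codimension exactly 8.
\end{example}

\begin{thebibliography}{HKLR}

\bibitem[AV]{AV}
Alesker, Semyon; Verbitsky, Misha; Plurisubharmonic functions on
hypercomplex manifolds and HKT-geometry. J. Geom. Anal. 16 (2006),
no. 3, 375--399. also: math.CV/0510140.

\bibitem[BS]{BS}
Bando, Shigetoshi; Siu, Yum-Tong; Stable sheaves and Einstein-Hermitian
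metrics. Geometry and analysis on complex manifolds, 39--50, World
Scientific, 1994.

\bibitem[Ca]{Ca}
Caffarelli, Luis A.; Regularity theorems for weak solutions of some
nonlinear systems. Comm. Pure Appl. Math. 35 (1982), 833--838.

\bibitem[CLN]{CLN}
Chern, Shiing-shen; Levine, Harold I.; Nirenberg, Louis; Intrinsic norms
on a complex manifold. Global Analysis, 119--139, Univ. Tokyo Press,
1969.

\bibitem[Do]{Do}
Donaldson, Simon K.; Anti self-dual Yang-Mills connections over complex
algebraic surfaces and stable vector bundles. Proc. London Math. Soc. 50
(1985), 1--26.

\bibitem[Gi]{Gi}
Giaquinta, Mariano; Multiple integrals in the calculus of variations and
nonlinear elliptic systems. Princeton Univ. Press, 1983.

\bibitem[GT]{GT}
Gilbarg, David; Trudinger, Neil S.; Elliptic partial differential
equations of second order. Second edition, Springer, 1983.

\bibitem[GR]{GR}
Grauert, Hans; Remmert, Reinhold; Plurisubharmonische Funktionen in
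komplexen R\"aumen. Math. Z. 65 (1956), 175--194.

\bibitem[HL]{HL}
Harvey, F. Reese; Lawson, H. Blaine; Removable singularities for
nonlinear subequations. Indiana Univ. Math. J. 63 (2014), 1525--1552.

\bibitem[HKLR]{HKLR}
Hitchin, N. J.; Karlhede, A.; Lindstr\"om, U.; Ro\v cek, M.;
Hyperk\"ahler metrics and supersymmetry. Comm. Math. Phys. 108 (1987),
535--589.

\bibitem[KV]{KV}
Kaledin, Dmitry; Verbitsky, Misha; Non-Hermitian Yang-Mills connections.
Selecta Math. 4 (1998), 279--320.

\bibitem[Lo]{Lo}
\L ojasiewicz, Stanis\l aw; Ensembles semi-analytiques. IHES, 1965.

\bibitem[Ma]{Ma}
Markman, Eyal; The Beauville-Bogomolov class as a characteristic class.
J. Algebraic Geom. 29 (2020), 199--245. also: arXiv:1105.3223.

\bibitem[OSS]{OSS}
Okonek, Christian; Schneider, Michael; Spindler, Heinz; Vector bundles
on complex projective spaces. Birkh\"auser, 1980.

\bibitem[PP]{PP}
Pedersen, Henrik; Poon, Yat Sun; Deformations of hypercomplex
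structures. J. Reine Angew. Math. 499 (1998), 81--99.

\bibitem[Sh]{Sh}
Shiffman, Bernard; On the removal of singularities of analytic sets.
Michigan Math. J. 15 (1968), 111--120.

\bibitem[Si]{Si}
Simpson, Carlos T.; Constructing variations of Hodge structure using
Yang-Mills theory and applications to uniformization. J. Amer. Math.
Soc. 1 (1988), 867--918.

\bibitem[Siu]{Siu}
Siu, Yum-Tong; A Hartogs type extension theorem for coherent analytic
sheaves. Ann. of Math. 93 (1971), 166--188.

\bibitem[TT]{TT}
Tao, Terence; Tian, Gang; A singularity removal theorem for Yang-Mills
fields in higher dimensions. J. Amer. Math. Soc. 17 (2004), 557--593.

\bibitem[U]{U}
Uhlenbeck, Karen K.; Removable singularities in Yang-Mills fields. Comm.
Math. Phys. 83 (1982), 11--29.

\bibitem[V1]{V1}
Verbitsky, Misha; Hyperholomorphic connections on coherent sheaves and
stability. Cent. Eur. J. Math. 9 (2011), 535--557. also:
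math.AG/0107182.

\bibitem[V2]{V2}
Verbitsky, Misha; Hyperholomorphic sheaves and new examples of
hyperk\"ahler manifolds. alg-geom/9712012.

\bibitem[V3]{V3}
Verbitsky, Misha; Positive forms on hyperk\"ahler manifolds. Osaka J.
Math. 47 (2010), 353--384. also: arXiv:0801.1899.

\end{thebibliography}
\end{document}
```

**Correction to the statement of Theorem 1.9.** Its last sentence ("In particular, if $\mathcal H^{4n-8}(Z)=0$ then $(E,h,\nabla)$ extends to all of $X$") is not proved and should be deleted, together with the last paragraph of the proof of that theorem. It should read: "In particular, if $Z$ contains no non-empty trianalytic subvariety, then $(E,h,\nabla)$ extends to all of $X$." This follows at once from (1), since $S\subset Z$ is then empty (see Remark 8.2). The finiteness of the energy, parts (1) and (2) of the theorem, and the proof of Verbitsky's conjecture do not depend on the deleted sentence.
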